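# Finite-time blow-up from bounded data for two-dimensional Oldroyd-B, Hookean viscoelasticity and non-resistive MHD

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the stress of a two-dimensional Oldroyd-B fluid can become infinite in finite time, on the plane or the torus, with no external force. The same holds for incompressible Hookean viscoelasticity and for viscous non-resistive MHD. The fluid starts from rest. The initial stress is bounded, has finite energy, and is smooth except at one point, near which it is homogeneous of degree zero. Until the blow-up time the solution is unique and its flow is Lipschitz. The proof uses the geometry of Dembski's blow-up "without boundary mass" for the porous medium equation, together with a nonlocal maximum principle.

## 1. Introduction

We study

$$
\begin{aligned}
&\mathrm{Re}\,(\partial_tu+u\cdot\nabla u)-\Delta u+\nabla p=\operatorname{div}\sigma,\qquad \operatorname{div}u=0,\\
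&\partial_t\sigma+u\cdot\nabla\sigma=(\nabla u)\sigma+\sigma(\nabla u)^T-\kappa(\sigma-\mu I).
\end{aligned}\tag{1}
$$

Here $\sigma$ is a positive semidefinite symmetric matrix, $(\nabla u)_{ij}=\partial_ju_i$, and $\kappa,\mu\ge0$. Either $\Omega=\mathbb R^2$ and $\mathrm{Re}>0$, or $\Omega=\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$ and $\mathrm{Re}\ge0$. When $\mathrm{Re}=0$, the velocity has mean zero and no initial velocity is prescribed.

System (1) contains three classical models.

* **Oldroyd-B:** $\kappa,\mu>0$, with conformation tensor $\sigma/\mu$.
* **Viscous non-resistive MHD:** $\kappa=\mu=0$ and $\sigma=B\otimes B$, where $\partial_tB+u\cdot\nabla B=(\nabla u)B$ and $\operatorname{div}B=0$.
* **Hookean viscoelasticity:** $\kappa=0$, $\mu=1$ and $\sigma=FF^T$, where $\partial_tF+u\cdot\nabla F=(\nabla u)F$.

Since the two-dimensional Navier–Stokes equations are globally regular, the basic large-data question for these models is whether an initially bounded stress can become infinite in finite time.

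### Previous results

Local well-posedness is known for stresses or magnetic fields in $H^s$ with $s>1$, and in critical Besov spaces [3, 15, 18]. Chemin and Masmoudi [3] showed that a two-dimensional Oldroyd-B solution continues as long as the stress is controlled. See [17, 22] for later criteria. Global results cover:

* data near equilibrium [6, 19, 20];
* discontinuous Hookean data close to the identity in $L^2\cap L^\infty$ (Hu and Lin [16]);
* modified equations, with stress diffusion [5] or a corotational derivative [21].

In the negative direction, mild ill-posedness in $L^\infty$ is known for Oldroyd-B [14], and norm inflation is known for non-resistive MHD [4, 25]. Simulations with forcing show exponential growth of the stress [24]. Finite-time singularities have been proved for scalar and one-dimensional models [2, 8], and in the form of self-intersection of a free boundary [10]. The recent smooth blow-up constructions for inviscid equations, such as [7, 26], do not cover (1). To my knowledge, no finite-energy solution of any of the three planar systems was known whose stress starts bounded and blows up after a positive time of existence.

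### Results

A *bounded solution* on $[0,T]$ is a distributional solution with

$$u\in L^\infty_t(L^2\cap L^\infty)\cap L^2_tH^1,\qquad \sigma-\mu I\in L^\infty_t(L^{3/2}\cap L^\infty).$$

For MHD and the Hookean model these bounds are imposed on $\sigma=B\otimes B$ and $\sigma=FF^T$. No symmetry is assumed.

**Theorem 1.** *Fix one of the three models, any values of its parameters, $T_0>0$ and $r_0\in(0,1)$. There is an initial datum with $u_0=0$ and*

* *$\sigma_0\ge\mu I$, for Oldroyd-B;*
* *$\operatorname{div}B_0=0$, for MHD;*
* *$F_0=(\nabla X_0)\circ X_0^{-1}$ with $X_0$ bi-Lipschitz and area preserving, for the Hookean model,*

*for which the following hold.*

1. *The datum is smooth away from the origin, and its derivatives of order $j\ge0$ are $O(|x|^{-j})$. For $|x|\ge r_0$ it equals $\mu I$, $0$ or $I$, respectively.*
2. *There is $T^*\in(0,T_0]$ such that, for each $T<T^*$, there is exactly one bounded solution on $[0,T]$. It satisfies $\nabla u\in L^3(0,T;L^\infty)$.*
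3. *This solution blows up:*
$$\limsup_{t\uparrow T^*}\|\sigma(t)\|_{L^\infty}=\infty,\qquad \int_0^{T^*}\|\nabla u(t)\|_{L^\infty}\,dt=\infty .$$

The blow-up also constrains smooth solutions.

**Corollary 2.** *Let $\sigma_0$ and $T^*$ be as in Theorem 1. Let $(u^n,\sigma^n)$ be bounded solutions of (1) on $[0,T^*]$, for instance smooth ones, with $u^n(0)=0$ and $\|\sigma^n(0)-\sigma_0\|_{L^{3/2}}\to0$. Then $\|\sigma^n\|_{L^\infty((0,T^*)\times\Omega)}\to\infty$.*

**Scope.** Theorem 1 settles the blow-up question in the scale-invariant class of Elgindi and Jeong [12, 13], which is also the setting of [9]. Unlike [9, 13], it needs no corner and no boundary. Our data differ from equilibrium by an element of $H^s$ for every $s<1$, but they are discontinuous at the origin. The problem for everywhere smooth data remains open. We also do not prove that the first singularity is located at the origin.

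### The idea

Dembski [9] studies densities $rP(t,\theta)$ in a wedge, with stream function $r^2G(t,\theta)$. They satisfy

$$\partial_tP+2GP'=G'P.$$

His key idea is to put the maximum of $P$ on the ray that repels the angular flow, and to let $P$ vanish on the edge that attracts it. A monotonicity property then shows that stretching beats transport. The wall carries no mass, but it is still needed, because gravity breaks rotational symmetry.

A magnetic field $B=\nabla^\perp(rP)$ obeys the same equation for $P$, and (1) is rotation invariant. A profile that vanishes on the edge can be reflected oddly across it. Copies of the wedge then fill the plane, and the wall disappears.

The velocity law is different, and it contains an elastic damping term of the same order as the driving term. We overcome this term with a time-dependent lower barrier for the vorticity (Section 3). The barrier replaces the profile construction and stability analysis of [9]. The use of discrete rotational symmetry, and the splitting into a homogeneous part and a remainder (Section 4), follow ideas of [12, 13].

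## 2. Homogeneous solutions

Let $m$ be a positive multiple of $4$, and let $L=\pi/m$. A *profile* is a tensor

$$\Sigma=R(\theta)\,e_r\otimes e_r+S(\theta)\,(e_r\otimes e_\theta+e_\theta\otimes e_r)+Q(\theta)\,e_\theta\otimes e_\theta,$$

where $R,S,Q$ are smooth and $2L$-periodic, $R$ and $Q$ are even, and $S$ is odd. Its divergence is

$$\operatorname{div}\Sigma=r^{-1}(k\,e_r+h\,e_\theta),\qquad k=S'+R-Q,\quad h=Q'+2S.$$

We call $\Sigma$ *admissible* if $\Sigma\ge0$ and $h=0$. Define $c$, $f$ and $v$ by

$$c=\frac1L\int_0^Lk,\qquad f(\theta)=\int_0^\theta(c-k),\qquad v''+4v=-2f,$$

with $v$ odd and $2L$-periodic. This determines $v$, because $f$ is odd and $2L$-periodic and $m>2$. With $\nabla^\perp=(-\partial_2,\partial_1)$, put

$$U=\nabla^\perp(\tfrac12r^2v)=r\,(-\tfrac12v'e_r+v\,e_\theta).$$

The vorticity of $U$ is $-f$, so $-\Delta U=r^{-1}(k-c)e_r$. For admissible $\Sigma$ we therefore have

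$$-\Delta U+\nabla(c\log r)=\operatorname{div}\Sigma.\tag{2}$$

This holds in distributions on $\mathbb R^2$, since $\nabla U$, $\log r$ and $\Sigma$ lie in $W^{1,1}_{\rm loc}$.

In the frame $(e_r,e_\theta)$,

$$\nabla U=\begin{pmatrix}-v'/2&-v''/2\\0&v'/2\end{pmatrix}+v\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$

The last term cancels the rotation of the frame along trajectories. Write $D=\partial_t+v\partial_\theta$. The stress equation in (1) for $(U,\Sigma)$ becomes

$$
\begin{aligned}
DQ&=v'Q-\kappa(Q-\mu),\\
DS&=-\tfrac12v''Q-\kappa S,\\
DR&=-v'R-v''S-\kappa(R-\mu).
\end{aligned}\tag{3}
$$

**Lemma 3.** *An admissible profile $\Sigma_0$ generates a unique smooth solution of (3) on a maximal interval $[0,T_1)$. If $T_1<\infty$, then $\|\Sigma(t)\|_\infty$ is unbounded. The solution stays admissible, and*

$$\partial_tk+(vk)'=Q(c-k)-\kappa k.\tag{4}$$

*Proof.* The constant $c$ is the mean of $R-Q$, and $f=c\theta-S-\int_0^\theta(R-Q)$. Hence $\|v\|_{C^{j+2}}\le C_j\|\Sigma\|_{C^j}$ for all $j\ge0$. Differentiating (3) and interpolating gives

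$$\tfrac{d}{dt}\|\Sigma\|_{C^j}\le C_j(1+\|\Sigma\|_\infty)(1+\|\Sigma\|_{C^j}).$$

Differences of solutions satisfy a linear estimate in $C^0$, with a constant controlled by their $C^1$ norms. The usual iteration along characteristics therefore gives existence, uniqueness and the continuation criterion. It preserves parity and periodicity.

Along characteristics, (3) has the form $\dot\Sigma=N\Sigma+\Sigma N^T-\kappa\Sigma+\kappa\mu I$, which preserves $\Sigma\ge0$. Differentiating (3) gives $DQ'=v''Q-\kappa Q'$. Thus $Dh=-\kappa h$, and $h$ stays zero. Similarly,

$$Dk=-v'k-\tfrac12(v'''+4v')Q-\tfrac12v''h-\kappa k.$$

This is (4), because $h=0$ and $v'''+4v'=2(k-c)$. ∎

## 3. Blow-up of the angular system

Set $z=\theta/L\in[0,1]$ and $\lambda=L^2$. In this section $v,S,f,R,k,c$ denote the rescaled quantities

$$v/L,\quad LS,\quad Lf,\quad L^2R,\quad L^2k,\quad L^2c.$$

The function $Q$ is unchanged. Primes denote $\partial_z$, and $D=\partial_t+v\partial_z$. Integrals without limits are over $[0,1]$. The functions $S,f,v$ vanish at both endpoints, and

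$$Q'=-2S,\qquad S^2\le RQ,\qquad k=S'+R-\lambda Q,$$

$$c=\int k,\qquad f=\int_0^z(c-k),\qquad -v''=2f+4\lambda v.$$

Equation (4) and the equation for $Q$ keep their form, and $(D+\kappa)S=(f+2\lambda v)Q$.

Integrate (4) over $[0,z]$ and use $\int_0^zQf'=Qf+2\int_0^zSf$. This gives

$$\dot c=2\int Sf-\kappa c,\tag{5}$$

$$(D+Q+\kappa)f=cv+2z\int Sf-2\int_0^zSf.\tag{6}$$

Write

$$b(t)=Q(t,0),\qquad q(t)=Q(t,1),\qquad \phi(z)=z(1-z).$$

**Proposition 4.** *There are absolute constants $\varepsilon,\delta>0$ with the following property. Let $\lambda\le\delta$, and let $\Sigma_0$ be admissible with $M:=b(0)>0$. Suppose that at $t=0$, on $[0,1]$,*

$$\max\{q,\kappa,\mu\}\le\delta M,\qquad S\ge-\delta M,\qquad f\ge c\,(\phi-\delta).\tag{H}$$

*Then $T_1\le 80/(\varepsilon M)$.*

Throughout this section $C$ denotes absolute constants. We choose $\varepsilon$ small first, and then $\delta$ small in terms of $\varepsilon$.

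### 3.1. Preliminaries

Positivity of the stress forces the pressure coefficient $c$ to dominate the hoop stress $Q$.

**Lemma 5.** *If $b>0$, $q\le\delta b$ and $\lambda\le\delta$, then*

$$\max Q\le2c,\qquad Q(z)\le4\delta c+4c(1-z).$$

*Proof.* Let $E=\int R=c+\lambda\int Q$. For $\eta>0$ we have $|(\sqrt{Q+\eta})'|\le\sqrt R$. Hence

$$\sqrt{Q(z)}\le\sqrt q+\sqrt{E(1-z)}.$$

It follows that $(1-\sqrt\delta)^2\max Q\le E\le c+\delta\max Q$. So $\max Q\le2c$ and $E\le2c$. Squaring the displayed inequality gives the second claim. ∎

Let $\mathcal G$ be the inverse of $-\partial_z^2$ with Dirichlet conditions. Its kernel satisfies

$$\phi(z)\phi(y)\le g(z,y)=\min(z,y)\,(1-\max(z,y))\le\phi(z).\tag{7}$$

Fix $\gamma=10^{-4}$ and $N=e^{1/\gamma}-1$, and define

$$\chi(z)=\gamma\log\big(1+N(1-z)\big),\qquad \beta=z\chi,\qquad n=1-\beta'.$$

The function $\chi$ is concave and decreases from $1$ to $0$. Also $(1-z)|\chi'|\le\gamma$, so

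$$(1-z)(1-\chi(z))\le\int(1-\chi)=\int(1-y)|\chi'|\le\gamma.$$

Since $n=1-\chi+z|\chi'|$, we obtain

$$\phi\le\beta\le N\phi,\qquad \int|y-\beta|\le\gamma,\qquad 0\le n\le C,\qquad (1-z)\,n\le2\gamma.\tag{8}$$

Our barrier for $f$ is $\varepsilon c\beta$. Put

$$W=f-\varepsilon c\beta,\qquad c_0=c(0).$$

Call a time *good* if, at that time and for all $z\in[0,1]$,

$$b\ge M,\quad q\le\delta M,\quad b+c\ge c_0,\quad S\ge-\sqrt\delta\,b,\quad W\ge-\delta c_0.\tag{9}$$

By Lemma 5, $c_0\ge M/2$. If $\varepsilon N\le1$, then (H) and (8) show that $t=0$ is good.

**Lemma 6.** *At every good time:*

* (a) $v\ge\varepsilon c\phi/20$;
* (b) $\dot b\ge\varepsilon cb/40$, $\ \dot b+\dot c>0$, *and* $(D+\kappa)(S+\sqrt\delta\,b)>0$ *on* $[0,1]$;
* (c) $(D+Q+\kappa)W\ge\varepsilon c^2\phi/1000$.

### 3.2. Proof of Lemma 6

**Step 1: basic bounds.** Lemma 5 gives $b\le2c$. Hence $c_0\le3c$ and $\kappa\le\delta b\le2\delta c$. By (9),

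$$f\ge W\ge-3\delta c,\qquad S\ge-2\sqrt\delta\,c.\tag{10}$$

Put $\rho(z)=\int_0^zR\ge0$ and $Y=cz-S$. The definition of $f$ gives

$$Y=f+\rho-\lambda\int_0^zQ\ \ge\ f+\rho-2\delta c.\tag{11}$$

In particular $f+S\le(1+2\delta)c$. Together with (10), this yields $|f|,|S|,|W|\le2c$.

**Step 2: proof of (a).** We have $v=2\mathcal Gf+4\lambda\mathcal Gv$. By (7), $\|v\|_\infty\le2c$, and then

$$|v-2\mathcal Gf|\le8\delta c\phi.\tag{12}$$

Also $\mathcal G\beta\ge\phi\int\phi^2=\phi/30$ and $\mathcal GW\ge-3\delta c\phi$. Therefore $v\ge(\varepsilon/15-14\delta)c\phi$, which proves (a).

**Step 3: proof of (b).** By (a), $v'(0)\ge\varepsilon c/20$. Hence

$$\dot b\ge(v'(0)-\kappa)b\ge\varepsilon cb/40.$$

Since $\int S=(b-q)/2$ and $S\ge-\sqrt\delta\,b$, we have $\int S_+\le b$. Thus $\int Sf\ge-3\delta cb-2\sqrt\delta\,cb$. By (5), $\dot c\ge-C\sqrt\delta\,cb$, and so $\dot b+\dot c>0$.

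Finally, $Q=b-2\int_0^zS\le2b$ and $v\ge0$. Hence

$$(D+\kappa)(S+\sqrt\delta\,b)\ge fQ+\sqrt\delta\,\dot b\ge\Big(-6\delta+\frac{\varepsilon\sqrt\delta}{40}\Big)cb>0.$$

**Step 4: the driving term beats the damping on $\beta$.** Define

$$\mathcal K\psi=2c\,\mathcal G\psi+2z\int S\psi-2\int_0^zS\psi .$$

In kernel form,

$$\mathcal K\psi(z)=2(1-z)\int_0^zY\psi\,dy+2z\int_z^1\big(c(1-y)+S\big)\psi\,dy.\tag{13}$$

We claim that

$$\mathcal K\beta-Q\beta\ge c\phi/500.\tag{14}$$

Integrating by parts with $2S=-Q'$ gives

$$\mathcal K\beta-Q\beta=2c\,\mathcal G\beta+z\int Q\beta'-\int_0^zQ\beta'.$$

Now use $\beta'=1-n$ and $z\int Q-\int_0^zQ=-2\mathcal GS$. We get

$$\mathcal K\beta-Q\beta=2\mathcal GY-2c\,\mathcal G(z-\beta)-z\int_z^1Qn+(1-z)\int_0^zQn .$$

The last term is nonnegative. By Lemma 5 and (8), $Qn\le(8\gamma+C\delta)c$. By (7) and (8), $\mathcal G(z-\beta)\le\gamma\phi$. So

$$\mathcal K\beta-Q\beta\ge2\mathcal GY-(10\gamma+C\delta)c\phi.\tag{15}$$

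By (10) and (11), $Y+5\delta c\ge\rho\ge0$. Put $J=\int\phi\,(Y+5\delta c)$. Then (7) gives $\mathcal GY\ge(J-5\delta c)\phi$.

We bound $J$ from below in two ways. First, $\int_y^1\phi=(1-y)^2(1+2y)/6$, so

$$J\ge\int\phi\rho\ge\frac16\int(1-y)^2R.$$

Second, using $S^2\le RQ$, $Q\le2c$ and the first bound,

$$J\ge\frac c{12}-\int y(1-y)S\ge\frac c{12}-\Big(\int y^2Q\Big)^{1/2}\Big(\int(1-y)^2R\Big)^{1/2}\ge\frac c{12}-2\sqrt{cJ}.$$

Since $\frac1{625}+\frac2{25}<\frac1{12}$, this forces $J\ge c/625$. Since $\frac2{625}-10\gamma>\frac1{500}$, inequality (14) now follows from (15).

**Step 5: proof of (c).** Let $\mathcal E=(D+Q+\kappa)W$. By (5) and (6),

$$\mathcal E=\mathcal Kf+c(v-2\mathcal Gf)-\varepsilon cQ\beta-2\varepsilon\beta\int Sf-\varepsilon cv\beta'.$$

We have $v\beta'\le v$, because $v\ge0$ and $\beta'\le1$. Substitute $f=\varepsilon c\beta+W$ and use (8), (12) and (14):

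$$\mathcal E\ge\Big(\frac\varepsilon{500}-C\varepsilon^2-C\delta\Big)c^2\phi+\Big[\mathcal KW-2\varepsilon c\,\mathcal GW-2\varepsilon\beta\int SW\Big].$$

By (13), the bracket equals $\int H(z,y)W(y)\,dy$, where

$$
H(z,y)=\begin{cases}
2z\big[(1-\varepsilon)c(1-y)+(1-\varepsilon\chi(z))S(y)\big],&y>z,\\[2pt]
2(1-z)\big[Y(y)-\varepsilon cy\big]-2\varepsilon\beta(z)S(y),&y<z.
\end{cases}
$$

*The range $y>z$.* Here $-4\sqrt\delta\,cz\le H\le6cz$ and $-3\delta c\le W\le2c$. Hence $HW\ge-C\sqrt\delta\,c^2z$.

*The range $y<z$.* Here $|H|\le Cc(1-z)$. Moreover $Y\ge W-2\delta c$ by (11), so

$$H\ge2(1-z)\big(W(y)-C\varepsilon c\big).$$

If $W(y)\ge0$, completing the square gives $HW\ge-C\varepsilon^2c^2(1-z)$. If $W(y)<0$, then (10) gives $HW\ge-C\delta c^2(1-z)$.

The two ranges have lengths $1-z$ and $z$. Integrating in $y$, we obtain

$$\mathcal E\ge\Big(\frac\varepsilon{500}-C\varepsilon^2-C\sqrt\delta\Big)c^2\phi.$$

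Choosing $\varepsilon$ small and then $\delta$ small proves (c). ∎

### 3.3. Proof of Proposition 4

The set of good times is closed in $[0,T_1)$ and contains $0$. Let $t_0$ be good.

The smooth function $\mathcal E$ vanishes at $z=0,1$ for all $t$, because $W$ and $v$ do. So $\mathcal E/\phi$ is continuous up to the endpoints. By Lemma 6 and continuity, on some interval $[t_0,t_0+\eta]$ we have

$$\dot b>0,\qquad \dot b+\dot c>0,\qquad v'(1)<0,$$

$$(D+\kappa)(S+\sqrt\delta\,b)>0,\qquad (D+Q+\kappa)(W+\delta c_0)\ge0.$$

In particular $\dot q\le-\kappa(q-\mu)$ there, so $q\le\max\{q(t_0),\mu\}\le\delta M$. Integrating the other inequalities, the last two along characteristics, shows that (9) holds on $[t_0,t_0+\eta]$.

Thus every time in $[0,T_1)$ is good. Lemmas 5 and 6 give $\dot b\ge\varepsilon b^2/80$. Hence $T_1\le80/(\varepsilon M)$. ∎

## 4. Finite-energy solutions

We return to the unscaled variables. A vector or tensor field is called *equivariant* if it is equivariant under the symmetry group of the square. Profiles and their velocities are equivariant, since $4$ divides $m$.

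**Proposition 7.** *Let $\Sigma_0$ be admissible with $T_1<\infty$. Let $\sigma_0$ be equivariant, smooth away from $0$, equal to $\Sigma_0$ near $0$, and equal to $\mu I$ for $|x|\ge1$. Let $u_0\in C_c^\infty(\Omega)$ be equivariant and divergence free. Then conclusions 2 and 3 of Theorem 1 hold for (1), with some $T^*\in(0,T_1]$.*

### 4.1. The remainder equations

Fix a smooth radial cutoff $\zeta$, supported in the unit disc $B_1$ and equal to $1$ for $r\le1/2$. Set

$$\bar u=\nabla^\perp(\tfrac12\zeta r^2v),\qquad \bar\sigma=\mu I+\zeta(\Sigma-\mu I),\qquad \bar p=\zeta c\log r.$$

We work on $[0,T]$ with $T<T_1$. Constants may now depend on $T$, the parameters and $\Sigma$. The fields $\bar u$ and $\bar\sigma-\mu I$ are supported in $B_1$, and

$$|\nabla^j\bar u|\le C_jr^{1-j},\qquad |\nabla^j(\bar\sigma-\mu I)|\le C_jr^{-j},\qquad |\partial_t\bar u|\le C.$$

Write $u=\bar u+w$ and $\sigma=\bar\sigma+\tau$, and let $\mathbb P$ be the Leray projector. By (2) and (3), system (1) becomes

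$$\mathrm{Re}\,\partial_tw-\Delta w=\mathbb P\big[\operatorname{div}\tau+e_1-\mathrm{Re}\,(u\cdot\nabla w+w\cdot\nabla\bar u)\big],\tag{16}$$

$$\partial_t\tau+u\cdot\nabla\tau=(\nabla u)\tau+\tau(\nabla u)^T-\kappa\tau+\mathcal N(w)+e_2,\tag{17}$$

where

$$\mathcal N(w)=(\nabla w)\bar\sigma+\bar\sigma(\nabla w)^T-w\cdot\nabla\bar\sigma,$$

$$e_1=\operatorname{div}\bar\sigma+\Delta\bar u-\nabla\bar p-\mathrm{Re}\,(\partial_t\bar u+\bar u\cdot\nabla\bar u).$$

The error $e_1$ is bounded and supported in $B_1$. The error $e_2$ is smooth and supported in $\{1/2\le r\le1\}$. Both are equivariant.

We use the spaces

$$X^j=W^{j,3/2}\cap W^{j,3},\qquad Z=B^{4/3}_{3/2,3}\cap B^{4/3}_{3,3},\qquad X_0^1=\{g\in X^1:g(0)=0\}.$$

They satisfy $Z\subset X^1\subset C^{1/3}\cap L^\infty\cap H^1$. Initially $\tau(0)\in X_0^1$. Also $w(0)=u_0-\bar u(0)\in Z$, because $\bar u(0)\in W^{2,p}$ for every $p<2$.

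**Transport estimate.** If $g(0)=0$, then $|g(x)|/|x|\le\int_0^1|\nabla g(sx)|\,ds$. Minkowski's inequality gives Hardy's inequality

$$\|g/r\|_{L^3(B_1)}\le3\|\nabla g\|_{L^3(B_1)}.\tag{18}$$

Let $w\in X^2$ be equivariant and divergence free. Then $w(0)=0$. The matrix $\nabla w(0)$ commutes with the symmetries of the square, so it is scalar. It is also trace free, so it vanishes. The same argument as for (18) then gives

$$\|\nabla w/r\|_{L^3(B_1)}+\|w/r^2\|_{L^3(B_1)}\le C\|w\|_{X^2}.$$

Consequently $\mathcal N(w)\in X_0^1$, with norm at most $C\|w\|_{X^2}$. By (18), multiplication by $\nabla\bar u$ is bounded on $X_0^1$.

Now let such a $w$ belong to $L^1_tX^2$. The flow of $u=\bar u+w$ is bi-Lipschitz, preserves area and fixes $0$. Composition with it is therefore bounded on $X_0^1$. Integration along the flow solves the linear equation (17) in $X_0^1$, and

$$\tfrac d{dt}\|\tau\|_{X^1}\le C(1+\|\nabla w\|_\infty)\|\tau\|_{X^1}+C(1+\|\tau\|_\infty)\|w\|_{X^2}+C.\tag{19}$$

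**Stokes estimates.** We use maximal regularity for the heat equation [23]. If $\mathrm{Re}>0$, $1<p<\infty$ and $\mathrm{Re}\,\partial_tw-\Delta w=\mathbb Pg$, then, uniformly for $t\le T$,

$$\|w\|_{C([0,t];B^{4/3}_{p,3})}+\|w\|_{L^3(0,t;W^{2,p})}\le C\big(\|w(0)\|_{B^{4/3}_{p,3}}+\|g\|_{L^3(0,t;L^p)}\big).\tag{20}$$

In particular, if $w(0)=0$ and $g=\operatorname{div}A$, then

$$\|w\|_{L^3(0,t;W^{1,p})}\le C\|A\|_{L^3(0,t;L^p)}.\tag{21}$$

We also use the kernel bound

$$\|e^{t\Delta}\mathbb P\operatorname{div}A\|_{p_2}\le Ct^{-\frac12-\frac1{p_1}+\frac1{p_2}}\|A\|_{p_1},\qquad 1<p_1\le p_2\le\infty.\tag{22}$$

If $\mathrm{Re}=0$, we use instead the elliptic estimates $\|w\|_{W^{2,p}}\le C\|g\|_p$ and $\|w\|_{W^{1,p}}\le C\|A\|_p$ at each time.

### 4.2. Local existence

Consider the equivariant divergence-free fields $w$ with

$$\|w\|_{L^3(0,t_1;X^2)}+\|w\|_{L^\infty(0,t_1;X^1)}\le K.$$

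This set is complete in the metric of $L^3_tX^1$. Given such a $w$, solve (17) for $\tau$. Then let $w^+$ solve (16), with the right side evaluated at $(w,\tau)$.

We have $\|w\|_{L^1_tX^2}\le t_1^{2/3}K$. So for small $t_1$, (19) gives $\|\tau\|_{X^1}\le2\|\tau(0)\|_{X^1}+1$. The convective terms in (16) are bounded in $X^0$ by $C(K+K^2)$. By (20) or its elliptic version, the map $w\mapsto w^+$ preserves the set if we take $K$ large and then $t_1$ small.

Take two inputs and put $\hat w=w_1-w_2$. The difference $\hat\tau=\tau_1-\tau_2$ is transported and stretched by $u_1$, with source

$$(\nabla\hat w)\sigma_2+\sigma_2(\nabla\hat w)^T-\hat w\cdot\nabla\bar\sigma-\hat w\cdot\nabla\tau_2.$$

By (18) and $X^1\subset L^\infty$, this source is bounded in $X^0$ by $C_K\|\hat w\|_{X^1}$. Hence

$$\|\hat\tau\|_{L^\infty_tX^0}\le C_Kt_1^{2/3}\|\hat w\|_{L^3_tX^1}.$$

The difference of the convective terms is also bounded in $X^0$ by $C_K\|\hat w\|_{X^1}$. Apply (21) to $\operatorname{div}\hat\tau$, and apply $\|e^{t\Delta}g\|_{X^1}\le Ct^{-1/2}\|g\|_{X^0}$ to the convective terms. This gives

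$$\|w_1^+-w_2^+\|_{L^3_tX^1}\le C_Kt_1^{1/2}\|\hat w\|_{L^3_tX^1}.$$

So the map is a contraction for small $t_1$. Its fixed point is a bounded solution of (1) with $\nabla u\in L^3_tL^\infty$.

The construction can start at any time in a compact subinterval of $[0,T_1)$. The time step depends only on that subinterval, on $\|\tau\|_{X^1}$ and, if $\mathrm{Re}>0$, on $\|w\|_Z$. Let $T^*\in(0,T_1]$ be the maximal time of existence in this class.

### 4.3. Uniqueness and stability

**Lemma 8.** *Let $(u,\sigma)$ be a solution constructed above on $[0,T]$. Let $(\tilde u,\tilde\sigma)$ be any bounded solution with the same initial velocity. Then*

$$\sup_{t\le T}\|\tilde\sigma(t)-\sigma(t)\|_{3/2}\le C\|\tilde\sigma(0)-\sigma(0)\|_{3/2}.$$

*The constant depends on $(\tilde u,\tilde\sigma)$ only through their $L^\infty$ norms. If $\tilde\sigma(0)=\sigma(0)$, the two solutions coincide.*

*Proof.* Let $\xi=\tilde u-u$ and $\eta=\tilde\sigma-\sigma$. Then

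$$\mathrm{Re}\,\partial_t\xi-\Delta\xi=\mathbb P\operatorname{div}\big[\eta-\mathrm{Re}\,(\tilde u\otimes\xi+\xi\otimes u)\big].$$

The bracket lies in $L^\infty_tL^{3/2}$. If $\mathrm{Re}>0$, then (22) and Hölder's inequality give

$$\|\xi(t)\|_{3/2}^3\le C\int_0^t\big(\|\eta\|_{3/2}^3+\|\xi\|_{3/2}^3\big).$$

Gronwall's inequality and (21) now give

$$\|\xi\|_{L^3(0,t;W^{1,3/2})}\le C\|\eta\|_{L^3(0,t;L^{3/2})}.\tag{23}$$

For $\mathrm{Re}=0$, (23) is the elliptic estimate. Next,

$$\partial_t\eta+\tilde u\cdot\nabla\eta=(\nabla u)\eta+\eta(\nabla u)^T-\kappa\eta+(\nabla\xi)\tilde\sigma+\tilde\sigma(\nabla\xi)^T-\xi\cdot\nabla\sigma.$$

Hardy's inequality with exponent $3/2<2$ needs no vanishing at the origin. Together with the Sobolev embedding, it gives

$$\|\xi\cdot\nabla\sigma\|_{3/2}\le C\|\xi/r\|_{L^{3/2}(B_1)}+\|\xi\|_3\|\nabla\tau\|_3\le C\|\xi\|_{W^{1,3/2}}.$$

Bounded solutions of transport equations with a divergence-free $L^1_tW^{1,1}_{\rm loc}$ velocity obey the chain rule [11]. We may therefore estimate $\eta$ in $L^{3/2}$. Using $\nabla u\in L^1_tL^\infty$ and (23), we find

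$$\|\eta(t)\|_{3/2}^3\le C\|\eta(0)\|_{3/2}^3+C\int_0^t\|\eta\|_{3/2}^3.$$

Gronwall's inequality and (23) finish the proof. ∎

### 4.4. Continuation while the stress is bounded

**Lemma 9.** *Let $(u,\sigma)$ be a bounded solution on $[0,T']$, where $T'\le T$, with $|\sigma|\le K$. Then $\|u\|_{L^\infty_{t,x}}$ is bounded in terms of $K$, $T$, the parameters, $\|u_0\|_{L^2\cap L^\infty}$ and $\|\sigma_0-\mu I\|_2$.*

*Proof.* For $\mathrm{Re}=0$ this follows from the elliptic $W^{1,3}$ estimate. Let $\mathrm{Re}>0$. The $L^2$ estimates for (1) give

$$\tfrac d{dt}\big(\mathrm{Re}\|u\|_2^2+\|\sigma-\mu I\|_2^2\big)+\|\nabla u\|_2^2\le C_K\|\sigma-\mu I\|_2^2.$$

This controls $\sigma-\mu I$ in $L^\infty_t(L^2\cap L^\infty)$ and $u$ in $L^\infty_tL^2\cap L^2_tH^1$. By Ladyzhenskaya's inequality, it controls $u$ in $L^4_{t,x}$.

Consider Duhamel's formula on an interval $I=[t_0,t_1]$. Use (22) with $(p_1,p_2)=(3,12)$ and the Hardy–Littlewood–Sobolev inequality in time. Then use (22) with $(6,\infty)$ and Hölder's inequality. In space-time norms over $I\times\Omega$, we get

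$$\|u\|_{12}\le C\big(1+\|u(t_0)\|_\infty+\|u\|_4\|u\|_{12}\big),$$

$$\|u\|_\infty\le C\big(1+\|u(t_0)\|_\infty+\|u\|_{12}^2\big).$$

Split $[0,T']$ into a controlled number of intervals on which $C\|u\|_4\le1/2$, and iterate. ∎

*Proof of Proposition 7.* Existence and uniqueness have been shown. It remains to prove blow-up.

The remainder $\tau(t)$ is continuous and vanishes at $0$. Hence $\|\sigma(t)\|_\infty\ge\|\Sigma(t)\|_\infty$. If $T^*=T_1$, the stress is therefore unbounded by Lemma 3.

Suppose that $T^*<T_1$ and that $\sigma$ is bounded on $[0,T^*)$. Then $\tau$ is bounded, and $u$ is bounded by Lemma 9. Put

$$y(t)=\int_0^t\|w\|_{X^2}^3,\qquad V(t)=\int_0^t\|\nabla w\|_\infty.$$

The convective terms in (16) are now bounded in $X^0$ by $C\|w\|_Z$. So (20) and Gronwall's inequality, or the elliptic estimate, give

$$\mathrm{Re}\,\|w(t)\|_Z^3+y(t)\le C+C\int_0^t\|\tau\|_{X^1}^3.\tag{24}$$

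Multiply (19) by $\|\tau\|_{X^1}^2$, apply Young's inequality, integrate, and insert (24). This gives

$$\|\tau(t)\|_{X^1}^3\le C+C\int_0^t(1+\|\nabla w\|_\infty)\|\tau\|_{X^1}^3.$$

Hence

$$\|\tau(t)\|_{X^1}^3+y(t)\le Ce^{CV(t)}.\tag{25}$$

For $j\ge0$ the Littlewood–Paley blocks satisfy

$$\|\Delta_je^{t\Delta}\mathbb P\operatorname{div}A\|_\infty\le C2^je^{-4^jt/C}\|A\|_\infty;$$

see [1]. Since $\sigma$ and $u\otimes u$ are bounded, Duhamel's formula shows that $u$ is bounded in $B^1_{\infty,\infty}$. For $\mathrm{Re}=0$ the same follows from the Stokes equation. As $\bar u$ is Lipschitz, $w$ is bounded in $B^1_{\infty,\infty}$ too. Splitting frequencies and using $X^2\subset C^{1,1/3}$, we obtain

$$\|\nabla w\|_\infty\le C\log(e+\|w\|_{X^2}).$$

Let $t_0<t<T^*$. Apply the inequality

$$\log(e+a)\le\log(e+y(t))+\frac a{e+y(t)}$$

with $a=\|w(s)\|_{X^2}$, and integrate over $s\in[t_0,t]$. This gives

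$$V(t)\le V(t_0)+C(T^*-t_0)\log(e+y(t))+C,$$

with $C$ independent of $t_0$. For $t_0$ close to $T^*$, (25) then yields $y\le C(t_0)(e+y)^{1/2}$. So $y$ and $V$ are bounded.

By (24) and (25), the norms that determine the local existence time stay bounded up to $T^*$. The solution therefore extends past $T^*$, a contradiction.

Thus $\sigma$ is unbounded in both cases. Along trajectories, $\|\sigma(t)\|_\infty\le C\exp(2\int_0^t\|\nabla u\|_\infty)$. Hence $\int_0^{T^*}\|\nabla u\|_\infty\,dt=\infty$. ∎

## 5. The initial data

Let $\varepsilon,\delta$ be as in Proposition 4. Choose a multiple $m$ of $4$ with $\lambda=(\pi/m)^2\le\delta/8$.

Choose a smooth concave function $P$ on $[0,1]$ that equals $1$ on $[0,1-\delta/4]$, is linear near $1$, and vanishes at $1$. Extend it evenly across $0$ and oddly across $1$. Then $P(\theta/L)$ is smooth and $2\pi$-periodic, and its square is even and $2L$-periodic.

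Let $\Lambda$ be large. The profiles below are written in the rescaled variables of Section 3.

### 5.1. MHD and Oldroyd-B

Set

$$B_0=\sqrt\Lambda\;\nabla^\perp\big(\zeta(r/r_0)\,rP(\theta/L)\big),\qquad \sigma_0=B_0\otimes B_0+\mu I.$$

Near the origin, $\sigma_0$ equals the admissible profile

$$Q=\Lambda P^2+\mu,\qquad S=-\Lambda PP',\qquad R=\Lambda P'^2+\lambda\mu.$$

Here $M=\Lambda+\mu$, $q=\mu$ and $k=-\Lambda P(P''+\lambda P)$. Write $k_-=\max(-k,0)$. By concavity of $P$,

$$S\ge0,\qquad k\le0\ \text{ on }[0,1-\delta/4],\qquad \int k_-\le\delta M/4.\tag{26}$$

### 5.2. Hookean viscoelasticity

Let $Q=\Lambda P^2+a$, with $a>0$ chosen so that $\int Q^{-1}=1$. Such an $a\le1$ exists, because $\int P^{-2}=\infty$. Moreover $a\to0$ as $\Lambda\to\infty$, because $\int Q^{-1}\to0$ for each fixed $a>0$. Put

$$S=-\Lambda PP',\qquad R=(\lambda+S^2)/Q.$$

This profile is admissible, and its determinant in the unscaled variables is $1$. We have $M=\Lambda+a$, $q=a$ and

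$$k=-\Lambda PP''+\frac{\lambda-\Lambda aP'^2}{Q}-\lambda Q.$$

On $[0,1-\delta/4]$ this equals $\lambda(Q^{-1}-Q)\le0$. Also $\int k_-\le(a\|P'\|_\infty^2+\lambda)M$. So (26) holds for large $\Lambda$.

We now realize this profile by a deformation. Regard $Q$ as a function of $\theta$, and define a circle diffeomorphism $\psi$ by $\psi^{-1}(\theta)=\int_0^\theta Q^{-1}$. It is odd and commutes with translation by $2L$. In polar coordinates, the map

$$X(r,\alpha)=\big(r\,\psi'(\alpha)^{-1/2},\ \psi(\alpha)\big)$$

preserves area. Its gradient in the polar frames, evaluated at $\theta=\psi(\alpha)$, is

$$\begin{pmatrix}Q^{-1/2}&-\frac12Q^{-1/2}\,\partial_\theta Q\\0&Q^{1/2}\end{pmatrix}.$$

Hence $(\nabla X\,\nabla X^T)\circ X^{-1}$ is the profile above.

Let $\psi_s=(1-s)\,\mathrm{id}+s\psi$ and $v_s=(\partial_s\psi_s)\circ\psi_s^{-1}$. Then $X$ is the time-one map of the field $\nabla^\perp(\frac12r^2v_s)$. Define $X_0$ as the time-one map of

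$$\nabla^\perp\big(\tfrac12\zeta(r/r_0)\,r^2v_s\big).$$

This map is bi-Lipschitz, area preserving, equivariant and smooth away from $0$. It equals $X$ near $0$ and the identity for $r\ge r_0$. Set $F_0=(\nabla X_0)\circ X_0^{-1}$ and $\sigma_0=F_0F_0^T$.

### 5.3. Proof of Theorem 1

Conclusion 1 holds by construction. In each case take $\Lambda$ so large that

$$\max\{q,\kappa,\mu\}\le\delta M,\qquad M\ge\frac{80}{\varepsilon T_0}.$$

Lemma 5 gives $M\le2c$. We check the last condition in (H), using (26).

On $[0,1-\delta/4]$ we have $f\ge cz\ge c\phi$. On $[1-\delta/4,1]$ we have $\phi\le\delta/4$, so

$$f=\int_z^1(k-c)\ge-\frac{\delta M}4-\frac{\delta c}4\ge-\frac{3\delta c}4\ge c(\phi-\delta).$$

Thus (H) holds, and Proposition 4 gives $T_1\le T_0$. Proposition 7 now proves the theorem for (1), and hence for Oldroyd-B.

For the other two models, let $\Phi_t$ be the flow of $u$. Define

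$$B(t)\circ\Phi_t=(\nabla\Phi_t)B_0\qquad\text{or}\qquad F(t)\circ\Phi_t=(\nabla\Phi_t)F_0.$$

The field $B$ is divergence free, since $\Phi_t$ preserves area. The tensor $B\otimes B$, or $FF^T$, solves the same linear equation as $\sigma$ with the same datum. So it equals $\sigma$. This gives existence and blow-up.

Conversely, by the chain rule [11], any bounded solution of either model yields a bounded solution of (1). Lemma 8 determines its velocity. The linear transport equation then determines $B$ or $F$. ∎

### 5.4. Proof of Corollary 2

Suppose that $|\sigma^n|\le K$ along a subsequence. Then $\|\sigma^n(0)-\mu I\|_2$ is bounded by interpolation, so $u^n$ is uniformly bounded by Lemma 9. By Lemma 8, $\sigma^n(t)\to\sigma(t)$ in $L^{3/2}$ for each $t<T^*$. Hence $|\sigma|\le K$ on $[0,T^*)$, which contradicts Theorem 1. ∎
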